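\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\def\d{{\mathrm{d}}}
\def\scri{{\mathscr{I}}}
\def\HH{{\mathcal{H}}}
\def\DD{{\mathcal{D}}}
\def\CC{{\mathcal{C}}}
\def\EE{{\mathcal{E}}}
\def\Sl{{\mathcal{S}}}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}

\begin{document}
\title{Formation and Final State of Radiating\\ Higher-dimensional Topological Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, in two steps, that dust bodies with radiating exteriors collapse to static black holes.

The first step concerns the Bizo\'n-Chmaj-Schmidt vacuum metrics and their analogues over any compact Sasaki-Einstein manifold. Asymptotically conical data with a trapped section and no anti-trapped section always evolve to a generalised Schwarzschild black hole. No smallness is assumed. The squashing decays at least as fast as the inverse of advanced time, and the final Bondi mass equals the final horizon mass.

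In the second step we construct such exteriors globally for homogeneous dust, including all the Bianchi IX interiors for which Mena, Nat\'ario and Tod found local exteriors. Under an explicit curvature condition on the surface of the body, the collapse starts from a slice whose vacuum sections are all untrapped.
\end{abstract}

\section{Introduction}

A black hole formed in collapse is expected to lose its distortions by radiation. In five dimensions this can be studied in vacuum with the squashed-sphere metrics of Bizo\'n, Chmaj and Schmidt (BCS) \cite{BCS}. Mena, Nat\'ario and Tod \cite{MNT} matched these metrics to collapsing dust built on the Eguchi-Hanson, $k$-Eguchi-Hanson and $k$-Taub-NUT spaces. Their theorem gives the exterior only near the matching surface. For boundary data close to Schwarzschild they expected a global exterior that settles down, but left this unproved.

The closest global results are the following. Dafermos and Holzegel \cite{DH} showed, for large and even triaxial data with a trapped surface, that null infinity is complete and that the horizon obeys a Penrose inequality. They did not identify the final state. Holzegel \cite{Hol} proved convergence to Schwarzschild, at the rate $1/v$, for small compactly supported biaxial perturbations. Large-data convergence is known for the spherical massless scalar field in four dimensions \cite{Chr,DRP,LO}, but it is explained in \cite{Hol} why the estimates of \cite{DRP} fail for the BCS system. We know of no earlier large-data convergence theorem for this system.

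In section 2 we prove one, with Holzegel's rate. It holds in every odd space-time dimension $n+2\geq5$, with the sphere replaced by any compact Sasaki-Einstein manifold. The main new step is a rescaling along the event horizon. It produces a static limit without any prior bound on the squashing or on the surface gravity, and we show that this limit must be Schwarzschild. The rate then follows by the red-shift and $r^p$ methods of Dafermos and Rodnianski \cite{DRR,DRN}.

In section 3 we build global exteriors for collapsing dust. The result covers the near-Schwarzschild cases of \cite{MNT}, the strongly squashed cases, and the $k$-Eguchi-Hanson case, for which no final state was predicted there. It also gives black holes with horizons such as connected sums of $S^2\times S^3$, formed from nonsingular one-ended data without closed outer trapped surfaces.

\section{Relaxation of Black Holes with Large Gravitational Waves}

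\subsection{The Exterior: a family of squashed metrics}

The cosmological constant is zero throughout. Let $n\geq3$ be odd and let $N$ be a compact Sasaki-Einstein $n$-manifold. Write its metric as $\d\sigma^2=\gamma+\vartheta^2$, where $\vartheta$ is the contact form and $\gamma$ the transverse metric. We consider
\begin{equation}\label{metric}
\d s^2=-4e^{\omega}\d u\,\d v+r^2\left(e^{2B}\gamma+e^{-2(n-1)B}\vartheta^2\right),
\end{equation}
with $\omega,r,B$ functions of $(u,v)$. For $N=S^3$, $\gamma=\frac14(\sigma_1^2+\sigma_2^2)$ and $\vartheta=\frac12\sigma_3$, this is the BCS metric. Squashed spheres of higher dimension appear in \cite{BCR}. We call the copies of $N$ \emph{sections}.

The metric $b^2\gamma+c^2\vartheta^2$ has Ricci eigenvalues $(n+1)b^{-2}-2c^2b^{-4}$ on $\ker\vartheta$ and $(n-1)c^2b^{-4}$ on the Reeb field \cite{BG}. The vacuum equations along $N$ say that $\Box\log b$ and $\Box\log c$ equal these eigenvalues, and the mixed equations hold identically. The scalar curvature of a section is $n(n-1)S(B)/r^2$, where
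\[
S(B)=\tfrac1n\left((n+1)e^{-2B}-e^{-2(n+1)B}\right).
\]
Note that $S(0)=1$, $S''(0)=-4(n+1)$, and $BS'(B)<0$ for $B\neq0$. With $\ell=\log r$, the equations along $N$ and $R_{uv}=0$ become
\begin{equation}\label{ev}
\begin{aligned}
\ell_{uv}&=-n\ell_u\ell_v-(n-1)e^{\omega-2\ell}S,\\
B_{uv}&=-\tfrac n2(\ell_uB_v+\ell_vB_u)+\tfrac12e^{\omega-2\ell}S',\\
\omega_{uv}&=n(n-1)\left(\ell_u\ell_v-B_uB_v+e^{\omega-2\ell}S\right).
\end{aligned}
\end{equation}
The remaining equations $R_{uu}=R_{vv}=0$ are
\begin{equation}\label{ray}
(e^{-\omega}r_u)_u=-(n-1)re^{-\omega}B_u^2,\qquad (e^{-\omega}r_v)_v=-(n-1)re^{-\omega}B_v^2.
\end{equation}
Where $r_u<0$, define the mass $m$ and the functions $A,\kappa,Q,K$ by
\[
A=1-\frac{2m}{r^{n-1}}=-e^{-\omega}r_ur_v,\quad \kappa=-\frac{e^\omega}{r_u},\quad Q=\frac{B_u}{r_u},\quad K=\frac{(n-1)(S-A)}{r}.
\]
Then $r_v=\kappa A$, and (\ref{ev})--(\ref{ray}) give
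\begin{gather}
2m_u=(n-1)\left(r^nAQ^2+r^{n-2}(1-S)\right)r_u,\label{mu}\\
2m_v=(n-1)\left(r^n\kappa^{-1}B_v^2+r^{n-2}(1-S)r_v\right),\label{mv}\\
(\log\kappa)_u=(n-1)rQ^2r_u,\qquad (\log|r_u|)_v=\kappa K.\label{kap}
\end{gather}
If $B\equiv0$ then $m$ is constant, and we call the solution \emph{Schwarzschild} whatever $N$ is.

\begin{Def}\label{adm}
Let $\Sigma_0$ be a compact curve, made of space-like and ingoing null pieces, running outwards from $(u_1,v_1)$ to $(u_0,v_0)$. Let $\CC$ be the outgoing ray $u=u_0$, $v\geq v_0$. Smooth vacuum data on $\Sigma=\Sigma_0\cup\CC$ are {\em admissible} if
\begin{enumerate}
\item $r_u<0$ on $\Sigma$;
\item $r\to\infty$ and $\partial_r(r^{n/2}B)=O(r^{-2})$ along $\CC$;
\item $r_v\leq0$ at the inner end $(u_1,v_1)$.
\end{enumerate}
\end{Def}

For example, take space-like data with $r_u<0$ that contain a trapped section and are a static Schwarzschild slice outside a compact set. They give admissible data if we choose $\CC$ in the Schwarzschild region.

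On $\CC$ we have $r_v>0$ by (\ref{ray}), and $m$ increases to a finite limit $M$ by (\ref{mv}). We normalise $v$ so that $\kappa=1$ on $\CC$ and $v\geq1$ on $\Sigma$. Then $v=r+O(1)$ on $\CC$. By (\ref{ray}), $r_u<0$ in the whole future development, so the metric can be written as
\[
-4\kappa^2A\,\d v^2+4\kappa\,\d v\,\d r+r^2\left(e^{2B}\gamma+e^{-2(n-1)B}\vartheta^2\right).
\]

\begin{Teo}\label{relax}
The development of any admissible data has a complete future null infinity $\scri^+$ and a future complete event horizon $\HH$, along which $r$ increases to a finite limit $r_+$. There is a constant $C$, depending on the solution, such that on and outside $\HH$
\[
|B|+|B_v|+|Q|\leq\frac Cv,\qquad |\kappa-1|+\left|A-1+\frac{r_+^{n-1}}{r^{n-1}}\right|\leq\frac C{v^2}.
\]
The final Bondi mass is $m_+=\frac12r_+^{n-1}$.
\end{Teo}

The proof occupies the rest of this section. From now on $c$ and $C$ denote positive constants.

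\subsection{Global Properties}

We first adapt the arguments of \cite{Daf,DH} to general $n$.

\begin{Prop}\label{hor}
There is $u_H\in(u_0,u_1]$ such that the development contains the whole region $\DD$ to the future of $\Sigma$ with $u\leq u_H$. On the rays $u<u_H$ we have $r_v>0$ and $r\to\infty$. On $\HH=\{u=u_H\}$ we have $r_v\geq0$ and $r^{n-1}\leq2M$. The mass is bounded on $\DD$.
\end{Prop}
\noindent{\bf Proof:} Suppose that $r_v\geq0$ in the past of a point with finite $v$. There $r$ and $m$ are monotone in both null directions, so $r$, $r^{-1}$ and $m$ are bounded. Also $\kappa$ is bounded above, by (\ref{kap}). Hence (\ref{mv}) bounds $\int B_v^2\,\d v$, and therefore $B$. Now (\ref{kap}) bounds $r_u$, so $e^\omega=-\kappa r_u$ and $r_v=\kappa A$ are bounded. The second equation of (\ref{ev}) is then a linear system for $(B_u,B_v)$ with bounded coefficients, and the third bounds $\omega$ in $C^1$. The solution of the semilinear system (\ref{ev}) therefore extends to the point.

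Suppose next that $r_v\geq0$ on $[u_0,u']\times\{v'\}$, with $v'\geq v_0$, and that $r^{n-1}>2M$ at $(u',v')$. Since $m\leq M$, we have $A>0$ on this segment. In particular $u'<u_1$, by (\ref{ray}). Consider the strip $[u_0,u'+\epsilon]\times[v',\infty)$ for small $\epsilon$. As long as $r_v\geq0$ there, monotonicity gives $m\leq M$ and $A\geq c$. So $r_v$ cannot vanish, and the solution exists on the whole strip. Equation (\ref{mu}) bounds $\int rQ^2|r_u|\,\d u$, whence $\kappa\geq c$ and $r_v\geq c$. Thus $r\to\infty$ on every outgoing ray of the strip.

Let $u_H$ be the supremum of those $u'$ for which $r\to\infty$ on all rays $u\leq u'$. On such rays $r_v>0$ by (\ref{ray}), so $u_H\leq u_1$. The first paragraph gives existence on $\DD$. The second gives $u_H>u_0$ and the bound on $\HH$. By monotonicity, $m$ lies between its extreme values on $\Sigma$. $\Box$

\medskip

Where $r$ is large we have $A\geq\frac12$, so (\ref{mu}) bounds $\int r^nQ^2\,\d r$ along the ingoing rays from $\CC$. The Cauchy-Schwarz inequality and (\ref{kap}) then give, uniformly in $\DD$ as $r\to\infty$,
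\begin{equation}\label{far}
B=O(r^{-(n-1)/2}),\qquad \kappa,\ A,\ r_v=1+O(r^{-2}),\qquad K=O(r^{-3}).
\end{equation}
Bondi time is, up to a constant factor, the integral of $e^\omega r_v^{-1}\d u$ at infinity. The function $e^\omega r_v^{-1}$ is nondecreasing in $v$, and on a curve of large constant $r$ we have $e^\omega r_v^{-1}\d u=\kappa\,\d v$. Hence Bondi time is unbounded, that is, $\scri^+$ is complete.

\subsection{The Horizon at late times}

In this subsection we use the coordinates $x=u_H-u$ and $y=y(v)$. We choose $y$ so that $y(v_0)=1$ and the transformed $\omega$ vanishes on $\HH$. Thus $y$ is an affine parameter on $\HH$. For $U=(\ell,B,\omega)$ the system (\ref{ev}) has the form
\begin{equation}\label{toda}
U_{xy}=\Gamma(U_x,U_y)+e^{l_1(U)}a_1+e^{l_2(U)}a_2.
\end{equation}
Here $\Gamma$ is a constant bilinear map, $a_1$ and $a_2$ are constant vectors, and
\[
l_1(U)=\omega-2\ell-2B,\qquad l_2(U)=\omega-2\ell-2(n+1)B.
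\]

\begin{Prop}\label{aff}
On $\HH$ the parameter $y$ is unbounded, $yr_y\to0$, and
\begin{equation}\label{flux}
\int_1^\infty y\,|U_y(0,y)|^2\,\d y<\infty.
\end{equation}
\end{Prop}
\noindent{\bf Proof:} On $\HH$ we have $r_{yy}=-(n-1)rB_y^2$ and $r_y\geq0$, so $\int B_y^2\,\d y<\infty$. If $y$ were bounded, $L=\int|U_y(0,y)|\,\d y$ would be finite. As long as $\int_1^y|U_y|\leq L+1$ on all rays $0\leq x\leq x_0$, the function $U$ is bounded and $|U_{xy}|\leq C(1+|U_x||U_y|)$. Gronwall's inequality in $y$ gives $|U_x|\leq C$. Gronwall's inequality in $x$ then gives
\[
|U_y(x,y)|\leq e^{Cx_0}\left(|U_y(0,y)|+Cx_0\right).
\]
For small $x_0$ this improves the assumed bound, which therefore holds for all $y$. So $r$ is bounded on rays outside $\HH$, a contradiction.

Now $r_y$ is nonincreasing and integrable on $[1,\infty)$. Hence $yr_y\to0$ and $\int y\ell_y^2\,\d y<\infty$. Integration by parts gives $\int y|r_{yy}|\,\d y<\infty$, which is the bound for $B_y$. $\Box$

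\medskip

By Cauchy-Schwarz, for every $\delta>0$ and $1\leq y\leq y'$,
\begin{equation}\label{slow}
\int_y^{y'}|U_y(0,\cdot)|\leq C\sqrt{\log(y'/y)}\leq C_\delta+\delta\log(y'/y).
\end{equation}
This does not bound $B$ on $\HH$, so our rescaling must allow $B$ to diverge. Take any sequence $y_j\to\infty$ and set
\[
\epsilon_j=\frac1{y_j},\qquad \lambda_j=\sum_{i=1,2}e^{l_i(U(0,y_j))},\qquad \theta_i^j=\lambda_j^{-1}e^{l_i(U(0,y_j))},
\]
\[
U^j(x,y)=U\left(\frac{x}{\lambda_jy_j},\,y_jy\right)-U(0,y_j),\qquad \epsilon_j\leq y\leq1.
\]
Then $U^j$ solves (\ref{toda}) with $a_i$ replaced by $\theta^j_ia_i$. Pass to a subsequence for which $\theta_i^j\to\theta_i$, so that $\theta_i\geq0$ and $\theta_1+\theta_2=1$. Let $U^*(z)$ be the $C^1$ solution of
\begin{equation}\label{ode}
(zU')'=z\,\Gamma(U',U')+\sum_i\theta_ie^{l_i(U)}a_i,\qquad U(0)=0,
\end{equation}
on its maximal interval $[0,z_*)$. It exists and is unique, because integrating once and dividing by $z$ gives a contraction for $U'$ near $z=0$. The function $\bar U(x,y)=U^*(xy)$ solves (\ref{toda}) with coefficients $\theta_ia_i$. It is the boost-invariant solution with constant data on a bifurcate horizon (compare \cite{FRW}).

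\begin{Prop}\label{limit}
For every $x_0<z_*$ we have $U^j(\cdot,1)\to U^*$ in $C^1([0,x_0])$.
\end{Prop}
\noindent{\bf Proof:} Put $W_j(y)=U^j(0,y)$ and $g_j=|W_j'|$. By (\ref{flux}), the integral $\int_{\epsilon_j}^1yg_j^2\,\d y$ is bounded, and $\int_\epsilon^1yg_j^2\,\d y\to0$ for each fixed $\epsilon>0$. In particular $W_j\to0$ pointwise on $(0,1]$. By (\ref{slow}), for every constant $C_0$,
\begin{equation}\label{quarter}
\exp\left(C_0\int_y^1g_j\right)\leq Cy^{-1/4}.
\end{equation}
Define $d_j=yg_j+\sum_i|\theta_i^je^{l_i(W_j)}-\theta_i|$. Then
\begin{equation}\label{err}
\int_{\epsilon_j}^1y^{-1/4}d_j\,\d y\to0.
\end{equation}
Indeed, by Cauchy-Schwarz the first term of $d_j$ contributes $O(\epsilon^{3/4})$ on $[\epsilon_j,\epsilon]$ and $o(1)$ on $[\epsilon,1]$. The other terms are handled by dominated convergence, using (\ref{quarter}).

Estimate (\ref{slow}) also gives $\lambda_j\geq cy_j^{-1/4}$. So for large $j$ the function $U^j$ is defined on $[0,x_0]\times[\epsilon_j,1]$, and $|U^j_x(x,\epsilon_j)|\leq C\epsilon_j^{3/4}$. Let
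\[
Z=U^j-W_j-\bar U,\qquad \zeta(y)=\max_{0\leq x\leq x_0}|Z_x(x,y)|.
\]
Then $Z(0,y)=0$, $|Z|\leq x_0\zeta$ and $\zeta(\epsilon_j)\leq C\epsilon_j^{3/4}$. Subtract the equations for $U^j$ and $\bar U$, and use $|\bar U_x|\leq Cy$, $|\bar U_y|\leq C$ and (\ref{quarter}). As long as $\zeta\leq1$ we find
\[
|Z_{xy}|\leq C\left(|Z_y|+(g_j+y^{-1/4})\zeta+d_j\right).
\]
Since $Z_y(0,y)=0$, Gronwall's inequality in $x$ removes the term $|Z_y|$ at the cost of a larger $C$. Gronwall's inequality in $y$, together with (\ref{quarter}), now gives
\[
\zeta(y)\leq C\epsilon_j^{1/2}+C\int_{\epsilon_j}^1s^{-1/4}d_j(s)\,\d s.
\]
By (\ref{err}) the right-hand side tends to zero. So for large $j$ the condition $\zeta\leq1$ persists up to $y=1$, and $\zeta(1)\to0$. $\Box$

\begin{Prop}\label{conv}
For every $\bar r$, the functions $B$, $Q$ and $m-m_+$ tend to zero as $v\to\infty$, uniformly on $\DD\cap\{r\leq\bar r\}$.
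\end{Prop}
\noindent{\bf Proof:} We determine the possible limits $U^*=(\ell^*,B^*,\omega^*)$. Put $P=e^{n\ell^*}$ and $E_i=\theta_ie^{l_i(U^*)}$. The first two components of (\ref{ode}) are
\begin{equation}\label{stat}
(zP')'=(n-1)P\left((n+1)E_1-E_2\right),\qquad (zP{B^*}')'=\tfrac{n+1}{n}P(E_1-E_2).
\end{equation}
By Proposition \ref{limit}, the limit satisfies $P'\geq0$ and the first constraint in (\ref{ray}). Drop the stars for a moment and write a dot for $z\,\d/\d z$. That constraint and the third component of (\ref{ode}) read
\[
\ddot\ell+\dot\ell^2+(n-1)\dot B^2=(1+\dot\omega)\dot\ell,\qquad
\ddot\omega=-n\left(\ddot\ell+\dot\ell^2+(n-1)\dot B^2\right).
\]
Therefore
\begin{equation}\label{komar}
P\,(1+z{\omega^*}')=1.
\end{equation}
In particular $\omega^*\leq0\leq\ell^*$, and $ze^{\omega^*}$ is increasing.

The difference $E_1-E_2$ has the sign of $\theta_1-\theta_2e^{-2nB^*}$. By (\ref{stat}), $B^*$ increases if $\theta_1>\theta_2$, decreases if $\theta_1<\theta_2$, and vanishes if $\theta_1=\theta_2$. Moreover
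\[
B(0,y_j)\to\tfrac1{2n}\log(\theta_1/\theta_2)\in[-\infty,\infty].
\]
Suppose that $\theta_1\neq\theta_2$. Then this limit is nonzero and has the sign of $B^*$. Hence, for large $j$, we have $1-S(B)\geq c$ on the segment of $y=y_j$ that corresponds to $[0,x_0]$, with $c$ independent of $x_0$. By (\ref{mu}), the increase of $2m$ along this segment is at least $c$ times the increase of $r^{n-1}$. Since $m$ is bounded, \emph{$P$ is bounded on $[0,z_*)$ whenever $\theta_1\neq\theta_2$.}

\emph{The case $\theta_1<\theta_2$.} Young's inequality gives $(n+1)E_1\leq\frac12E_2+C$. Since $zP'\geq0$, the first equation of (\ref{stat}) yields $\int_0^z(E_1+E_2)\leq Cz$. Then (\ref{stat}) and (\ref{komar}) bound ${U^*}'$, so $z_*=\infty$. For $z\geq1$ we have $zP{B^*}'\leq-c$, and so $B^*\to-\infty$. For large $z$ it follows that $(zP')'\leq-ce^{\omega^*}\leq-c/z$. This contradicts $P'\geq0$.

\emph{The case $\theta_1\geq\theta_2$.} Here $E_2\leq E_1\leq1$, so $0<(zP')'\leq CP$. Again ${U^*}'$ is bounded and $z_*=\infty$. Also $P'>0$ and $zP'$ increases, so $P\to\infty$. This excludes $\theta_1>\theta_2$.

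We conclude that $\theta_1=\theta_2$, $B(0,y_j)\to0$ and $B^*\equiv0$, and that $\ell^*$ increases to infinity with positive derivative. By Proposition \ref{limit}, $B$ and $Q$ tend to zero uniformly on $\{y=y_j,\ r\leq\bar r\}$. The sequence $\lambda_j$ is now bounded, so at the point $(0,y_j)$
\[
A=r_xr_y=\lambda_j\,r\,\ell^j_x(0,1)\cdot y_jr_y\to0.
\]
Thus $m(0,y_j)\to m_+$, and (\ref{mu}) extends this limit uniformly to $r\leq\bar r$. Every sequence $y_j\to\infty$ has a subsequence with these properties, which proves the proposition. $\Box$

\subsection{Decay}

We return to the coordinate $v$. Put $A_+=1-(r_+/r)^{n-1}$, and let $\Phi(r)$ be the solution of the static linearised equation
\[
(r^nA_+\Phi')'=2(n+1)r^{n-2}\Phi
\]
that is analytic at $r_+$, with $\Phi(r_+)=1$. It is positive and increasing from slightly below $r_+$ onwards. Infinity is a regular singular point, with behaviours $r^2$ and $r^{-n-1}$. Since $\Phi$ does not decay,
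\[
q:=\frac n{2r}+\frac{\Phi'}\Phi\quad\mbox{satisfies}\quad rq\to\frac n2+2.
\]
Set $w=B/\Phi$, $Y=w_u/r_u$ and $\psi=r^{n/2}B$.

Fix a large radius $\bar r>\max_{\Sigma_0}r$. Define a time function $\tau$ by $\tau=v$ for $r\leq\bar r$, extended to $r\geq\bar r$ as a constant along outgoing rays. For $r\geq\bar r$, (\ref{kap}) and (\ref{far}) show that $v=\tau+r+O(1)$ and that $|r_u|\,\d u$ is comparable to $\d\tau$. We write $\bar w$ and $\bar w_v$ for the values of $w$ and $w_v$ at $r=\bar r$.

Let $m_H(\tau)$ be the mass on $\HH$, and let $M_B(\tau)$ be the Bondi mass, that is, the limit of $m$ along the outgoing ray. The energy $\EE=M_B-m_H$ is nonincreasing, and $m_H\leq m_+\leq M_B$. On each level set of $\tau$ define
\[
I=\int_{r\leq\bar r}e^{-\nu r}Y^2\,\d r,\quad
J=\int_{r\geq\bar r}\left(\psi_v^2+\frac{\psi^2}{r^2}\right)\d v,\quad
F_p=\int_{r\geq\bar r}r^p\psi_v^2\,\d v,
\]
where $\nu$ will be chosen after $\bar r$. For large $\tau$ the field $B$ is small, so $1-S$ is comparable to $B^2$. Equations (\ref{mu})--(\ref{mv}) and the one-dimensional Sobolev inequality then give
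\begin{equation}\label{comp}
\sup_{r\leq\bar r}w^2\leq C(I+\bar w^2),\qquad c\,(J+\bar w^2)\leq\EE\leq C(I+J+\bar w^2).
\end{equation}

\begin{Prop}\label{energy}
$\EE+I=O(\tau^{-2})$.
\end{Prop}
\noindent{\bf Proof:} \emph{The region $r\geq\bar r$.} From (\ref{ev}),
\begin{equation}\label{psi}
\psi_{uv}=\frac{\kappa r_u}{r^2}\left(\frac{n(n-1)}2S-\frac{n^2}4A-\frac{S'(B)}{2B}\right)\psi.
\end{equation}
By (\ref{far}) the right-hand side is $r_u(\alpha r^{-2}+O(r^{-3}))\psi$, where $\alpha=(\frac n2+1)(\frac n2+2)$. Using (\ref{kap}), we obtain for $p=1,2$
\begin{multline*}
(r^p\psi_v^2)_u+(\alpha|r_u|r^{p-2}\psi^2)_v\\
=-|r_u|\left(pr^{p-1}\psi_v^2+\alpha(2-p)r^{p-3}\psi^2+O(r^{p-3})|\psi\psi_v|+O(r^{p-5})\psi^2\right).
\end{multline*}
For $p=1$ the errors are absorbed if $\bar r$ is large. For $p=2$ they are at most $r\psi_v^2+Cr^{-3}\psi^2$.

Integrate over $\tau_1\leq\tau\leq\tau_2$, $v\leq V$, discard the positive term on $v=V$, and let $V\to\infty$. The boundary $r=\bar r$ contributes $\bar r^p\int(\psi_v^2-\alpha r_v\bar r^{-2}\psi^2)\,\d\tau$ to the left-hand side. There we have $\psi_v=qr_v\psi+r^{n/2}\Phi w_v$. Since $(\frac n2+2)^2>\alpha$, the integrand is at least $c\bar w^2-C\bar w_v^2$ if $\bar r$ is large. Fixing such an $\bar r$, we get
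\begin{align}
F_1(\tau_2)+\int_{\tau_1}^{\tau_2}(J+\bar w^2)\,\d\tau&\leq CF_1(\tau_1)+C\int_{\tau_1}^{\tau_2}\bar w_v^2\,\d\tau,\label{p1}\\
F_2(\tau_2)+\int_{\tau_1}^{\tau_2}F_1\,\d\tau&\leq CF_2(\tau_1)+C\int_{\tau_1}^{\tau_2}(J+\bar w_v^2)\,\d\tau.\label{p2}
\end{align}
These hold from $\CC$ onwards. As $F_2$ is finite on $\CC$, it is finite for all $\tau$.

\emph{The region $r\leq\bar r$.} We have $\Box B=-S'/(2r^2)$ and $\Box\Phi=A\Phi''+((n-1)S+A)\Phi'/r$. By Proposition \ref{conv}, as $v\to\infty$ both functions satisfy an equation of the form $\Box f=(2(n+1)r^{-2}+o(1))f$. Their quotient therefore obeys
\[
w_{uv}=|r_u|\left(q(w_v+\kappa AY)+o(1)w\right).
\]
With (\ref{kap}) this gives
\begin{multline*}
(e^{-\nu r}|r_u|Y^2)_v-(e^{-\nu r}w_v^2)_u
=-e^{-\nu r}|r_u|\Big(\kappa\big(K+(\nu+2q)A\big)Y^2\\
+2q(1+\kappa A)Yw_v+(\nu+2q)w_v^2+o(1)|w|(|Y|+|w_v|)\Big).
\end{multline*}
Here $0\leq A\leq C$. At late times we also have $c\leq\kappa\leq1$ and $K\geq c$, by (\ref{kap}), (\ref{far}) and Proposition \ref{conv}. So the quadratic form in $(Y,w_v)$ is uniformly positive definite once $\nu$ is large.

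On $\HH$, equation (\ref{mv}) gives $w_v^2\leq C(B_v^2+r_vB^2)\leq Cm_H'$. Integrate the last identity in $u$ at fixed $v=\tau$, discard the positive term in $Y^2$ at $r=\bar r$, and use (\ref{comp}). For large $\tau$ the result is
\begin{equation}\label{near}
I'+c\,(I+\bar w_v^2)\leq Cm_H'+o(1)\,\bar w^2.
\end{equation}

\emph{Conclusion.} Add a large multiple of the integral of (\ref{near}) to (\ref{p1}). For large $\tau_1$ the term $o(1)\bar w^2$ is absorbed, and $\int_{\tau_1}^\infty m_H'\,\d\tau\leq\EE(\tau_1)$. With $G=I+F_1+\EE$ we obtain
\begin{equation}\label{G}
G(\tau_2)+\int_{\tau_1}^{\tau_2}(\EE+I+\bar w_v^2)\,\d\tau\leq CG(\tau_1).
\end{equation}
Together with (\ref{p2}) this shows that $G$ is integrable. Hence $\tau G(\tau)\leq C\int_{\tau/2}^\tau G\leq C$. Using (\ref{G}) again, $\tau\EE(2\tau)\leq\int_\tau^{2\tau}\EE\leq C/\tau$.

Finally, (\ref{near}) gives $I'+cI\leq C(m_H'+\EE)$. Integrating from $\tau/2$ to $\tau$ yields $I(\tau)\leq Ce^{-c\tau/2}+C\EE(\tau/2)$. $\Box$

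\medskip

\noindent{\bf Proof of Theorem \ref{relax}:} Both completeness statements have been proved, and $M_B\to m_+$ because $\EE\to0$. It remains to prove the pointwise bounds. Throughout $\DD$ we have $\tau\geq\max(1,v-r-C)$, and so $r\tau\geq cv$.

Proposition \ref{energy}, (\ref{comp}) and Cauchy-Schwarz along outgoing rays give $|\psi|\leq Cr^{1/2}/\tau$. Hence $|B|\leq C/v$. Integrating (\ref{psi}) inwards from $\CC$ gives
\[
|\psi_v|\leq Cv^{-2}+C\int r^{-3/2}\tau^{-1}\,\d r\leq C/v,
\]
as one sees by splitting the integral at $r=v/2$. This bounds $B_v$. Next, (\ref{ev}) and (\ref{kap}) give
\[
(r^{n/2}Q)_v+\kappa K\,r^{n/2}Q=-r^{n/2}\left(\frac{nB_v}{2r}+\frac{\kappa S'}{2r^2}\right)=O\left(\frac{|\psi_v|}r+\frac{|\psi|}{r^2}\right).
\]
For $r\leq\bar r$ we have $\kappa K\geq c$ at late times, so $|Q|\leq C/v$ there. For $r\geq\bar r$, the function $K$ is integrable along outgoing rays, and the integral of the right-hand side is $O(J^{1/2})$. Thus $|Q|\leq Cr^{-n/2}/\tau\leq C/v$ everywhere.

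By (\ref{kap}), $|\log\kappa|\leq C\int r^{-2}\tau^{-2}\,\d r\leq Cv^{-2}$. Lastly $|m-m_+|\leq\EE(\tau)$, so $|A-A_+|\leq C(r\tau)^{-2}\leq Cv^{-2}$. $\Box$

\section{Collapse of Dust with a Global Radiating Exterior}

\subsection{The Interiors}

Let $(X,h)$ be a compact connected Riemannian $(n+1)$-manifold with $\mathrm{Ric}=kh$ and boundary $N$. Suppose that in a collar $s\leq0$ of the boundary
\begin{equation}\label{collar}
h=\d s^2+f(s)^2\left(e^{2\beta(s)}\gamma+e^{-2(n-1)\beta(s)}\vartheta^2\right).
\end{equation}
As shown in \cite{MNT}, the metric $-\d t^2+R(t)^2h$ describes dust, with density proportional to $R^{-n-1}$, when
\begin{equation}\label{fried}
\dot R^2+\frac kn=\mu_0R^{1-n},\qquad\mu_0>0.
\end{equation}
We take the contracting branch, on which $\dot R$ decreases to $-\infty$ as $R\to0$, and call the result a \emph{dust body}. Its matching surface $\Omega$ is $s=0$.

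\begin{Def}
A {\em global exterior} of a dust body is a vacuum metric (\ref{metric}), matched to it along $\Omega$, that contains the development of admissible data whose inner end lies on $\Omega$.
\end{Def}

This includes any matched exterior that evolves from a slice satisfying the first two conditions of Definition \ref{adm}, provided the evolution reaches a trapped section of $\Omega$. Indeed, one can start $\Sigma_0$ with the ingoing ray through that section.

\begin{Teo}\label{collapse}\hspace{1cm}
\begin{enumerate}
\item Every dust body has a global exterior. Every global exterior has complete $\scri^+$ and settles down to Schwarzschild as in Theorem \ref{relax}.
\item Suppose that $\partial X$ has positive mean curvature and positive scalar curvature, that is,
\begin{equation}\label{cond}
f'(0)>0,\qquad e^{-2n\beta(0)}<n+1.
\end{equation}
Then the black hole can be made to form from a complete one-ended space-like slice $\Sl$ with the following properties. It has constant $t$ in the dust, and it is a static Schwarzschild slice outside a compact set. All its vacuum sections satisfy $r_u<0<r_v$, and $\Sl\cap\Omega$ is visible from $\scri^+$.
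\item Consider a family of dust bodies for which $(X,h)$ has bounded diameter and the data $(k,\mu_0,f,f',\beta,\beta')$ at $s=0$ converge. Suppose that the limit has $k\leq0$, $\beta=\beta'=0$ and $\mu_0,f,f'>0$. Then, close enough to the limit, $\Sl$ can also be chosen to lie entirely outside the black hole.
\end{enumerate}
\end{Teo}

\subsection{Matching}

Let $\eta$ be conformal time, and put $u=\frac12(\eta-s)$, $v=\frac12(\eta+s)$. In the collar the dust metric has the form (\ref{metric}), with $e^\omega=R^2$, $r=Rf$ and $B=\beta$. On $\Omega=\{u=v\}$,
\begin{equation}\label{bdry}
r_u=R(f\dot R-f'),\qquad r_v=R(f\dot R+f').
\end{equation}
We shall use three constructions.

\medskip
\noindent\emph{(a) Local matching, as in \cite{MNT}.} The curve $\Omega$ is noncharacteristic, so (\ref{ev}) has a unique solution near it with the same $U$ and $\d U$ on $\Omega$ as the dust. The two fundamental forms then match.

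For this solution only $R_{uu}$ and $R_{vv}$ can be nonzero. By the Gauss-Codazzi equations, the contraction of the Einstein tensor with the normal to $\Omega$ is the same on both sides, and it vanishes for comoving dust. So $R_{uu}=R_{vv}=0$ on $\Omega$. The Bianchi identities $(r^nR_{uu})_v=(r^nR_{vv})_u=0$ now show that the solution is vacuum.

\medskip
\noindent\emph{(b) Prolonging a null ray.} On a null ray along which $\d r\neq0$, we may continue $B$ as any smooth function of $r$ and find $\omega$ from (\ref{ray}). The transversal derivatives of $U$ solve linear ordinary differential equations along the ray. Hence the characteristic problem extends the solution to a thin strip around any compact part of the prolonged ray. In two dimensions this works in either time direction. Along the ray, (\ref{mu}) or (\ref{mv}) is the linear equation
\begin{equation}\label{Aode}
\frac{\d A}{\d r}=(n-1)\left(\frac{S-A}r-rA\left(\frac{\d B}{\d r}\right)^2\right).
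\end{equation}
In particular, $A>0$ is preserved as $r$ increases, provided $S>0$.

\medskip
\noindent\emph{(c) Closing off a slice.} On a space-like curve tangent to $\nabla r$, the free data are $\widetilde Q=B_v/r_v$ and $Q$, as functions of $r$. They determine $B$ and $m$ by
\[
\frac{\d B}{\d r}=\frac{\widetilde Q+Q}2,\qquad
2\frac{\d m}{\d r}=(n-1)\left(r^nA\,\frac{\widetilde Q^2+Q^2}2+r^{n-2}(1-S)\right).
\]
The momentum constraint then fixes the radial component of the second fundamental form algebraically.

Suppose that such a curve ends at a point where $A>0$ and $B$ is small. Continue the data smoothly, cutting off $\widetilde Q$ and $Q$ in a short interval, and then bring $B$ to zero over a unit interval. The data keep $A>0$ and are Schwarzschild further out. The added mass tends to zero with $|B|$ and the length of the short interval.

\medskip

\noindent{\bf Proof of Theorem \ref{collapse}:} \emph{Part 1.} By (\ref{bdry}), $r_u$ and $r_v$ are negative on $\Omega$ at late times. Start from (a), and use (b) to prolong to the past the ingoing ray through such a point, with $B=0$ for large $r$. There $m$ is constant, so eventually $A>0$. From a point with $B=0$ and $A>0$, prolong the outgoing ray to infinity, keeping $S>0$ and taking $B=0$ for large $r$. By (\ref{Aode}), $r_u<0$ on it.

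The two rays carry admissible data. By uniqueness, their development agrees near the ingoing ray with the solution already constructed. Together with a thin neighbourhood of $\Omega$, this gives a global exterior. The second assertion is Theorem \ref{relax}.

A causal curve that enters the dust can leave it only at a later time, hence at a larger $u$. So $\HH$ is also the event horizon in the vacuum part of the matched space-time.

\emph{Part 2.} The Gauss equation of $\partial X$ is
\begin{equation}\label{gauss}
f'^2+\frac{kf^2}n=S(\beta)+f^2\beta'^2,
\end{equation}
and the right-hand side is positive by (\ref{cond}). From (\ref{fried}) and (\ref{bdry}), we have $r_u<0$ on $\Omega$, while $r_v$ changes from positive to negative at exactly one point $(v_*,v_*)$.

Choose $u_-<v_*$ such that the solution of (a) exists near the triangle
\[
T=\{u_-\leq u\leq v\leq v_*\}
\]
and has $S>0$ there. This holds if $u_-$ is close to $v_*$. By (\ref{ev}),
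\[
(r^n)_{uv}=-n(n-1)e^\omega r^{n-2}S<0\quad\mbox{on }T.
\]
Integrating from $\Omega$ shows that $r_u<0<r_v$ on $T$, except at $(v_*,v_*)$.

Use (b) to prolong the ray $u=u_-$, keeping $S>0$, to a point $p$ beyond $T$ where $B=0$. Then $A>0$ along the ray, and in particular $2m(p)<r(p)^{n-1}$. In a thin strip just to the past of this ray, draw a space-like curve that leaves $(u_-,u_-)$ with constant $\eta$ and ends near $p$ as an integral curve of $\nabla r$. Close it off by (c). If the end is near enough to $p$, the total mass $M$ can be made to satisfy
\begin{equation}\label{vis}
2M<r(p)^{n-1}.
\end{equation}
Together with the dust slice, this curve defines $\Sl$.

Take $v_1$ slightly larger than $v_*$. Let $\Sigma_0$ follow the ingoing ray $v=v_1$ from $\Omega$ back to $\Sl$, and then follow $\Sl$ into the Schwarzschild region, where we attach $\CC$. These data are admissible and, as in part 1, give a global exterior. Their development, the triangle $T$, and the part of the dust to the future of $\Sl$ and to the past of $(v_1,v_1)$ all lie in the domain of dependence of $\Sl$.

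The radius increases outwards along $\Sigma_0$ and decreases along ingoing rays. By Proposition \ref{hor}, every point of the development with $u\geq u_H$ therefore has $r^{n-1}\leq2M$. So (\ref{vis}) gives $u_-<u_H$, and $\Sl\cap\Omega$ is visible from $\scri^+$.

\emph{Part 3.} For the limiting data, the solution of (a) is Schwarzschild with some mass $m_0>0$ \cite{MNT}, and it exists on $T$ for every $u_-<v_*$. Fix $u'<v_*$, so that $r^{n-1}>2m_0$ at $(u',u')$. Since $k\leq0$, conformal time is unbounded to the past. We can therefore fix $u_-$ such that $2(u'-u_-)$ exceeds the diameters of all the $(X,h)$.

By continuous dependence on the compact set $T$, nearby data give solutions on the corresponding triangles with $B$ small and $m$ close to $m_0$. Repeat part 2, with $p$ just beyond $T$ and without prolonging the ray. By (c), $M$ can be taken close to $m_0$, so $r^{n-1}>2M$ on the ray $u=u'$. Hence $u'<u_H$. Light from any point of the dust slice reaches $\Omega$ before $(u',u')$, so all of $\Sl$ is visible from $\scri^+$. $\Box$

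\begin{Prop}\label{notrap}
In part 2, suppose that (\ref{collar}) holds on all of $X$ except a submanifold of codimension at least two. Then no closed hypersurface bounding a compact region of $\Sl$ is outer trapped or marginally outer trapped.
\end{Prop}
\noindent{\bf Proof:} In the dust, the outward null expansion of a section has the sign of $\dot R+f'/f$, which is positive at $s=0$. The Einstein condition gives
\[
(f'/f)'=-k/n-(f'/f)^2-(n-1)\beta'^2.
\]
By (\ref{gauss}), $k/n+(f'/f)^2>0$ at $s=0$, so $f'/f$ increases inwards. Thus every section of $\Sl$ has positive outward expansion. A closed hypersurface touches a section from the inside at its outermost point, and its expansion there is at least that of the section. $\Box$

\subsection{Examples}

In each example $X$ is the region $\rho\leq\rho_0$ of a smooth Einstein manifold. Part 1 of Theorem \ref{collapse} always applies, and Proposition \ref{notrap} applies whenever part 2 does. For the metrics of \cite{MNT} with other parameter values part 1 still holds, since its proof uses only the collar.

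\subsubsection{The Eguchi-Hanson and Calabi metrics}

Let $N$ be the unit circle bundle of the canonical bundle of a positive K\"ahler-Einstein manifold. Calabi's Ricci-flat metric \cite{Cal} on the canonical bundle is
\begin{equation}\label{cal}
h=\Delta^{-1}\d\rho^2+\rho^2\gamma+\rho^2\Delta\,\vartheta^2,\qquad \Delta=1-(a/\rho)^{n+1}.
\end{equation}
For $n=3$ it is the Eguchi-Hanson metric \cite{EH}, with $N=S^3/\mathbb Z_2$. Here $e^{-2n\beta}=\Delta<1$, and $f^n=\rho^n\Delta^{1/2}$ is increasing. So part 2 holds for \emph{every} $\rho_0>a$, although $\beta(0)\to\infty$ as $\rho_0\to a$. Part 3 holds for small $a/\rho_0$.

For $n=5$, the del Pezzo surfaces obtained by blowing up $j$ points of $\mathbb{CP}^2$, with $3\leq j\leq8$, give horizons diffeomorphic to the connected sum of $j$ copies of $S^2\times S^3$ \cite{BG}.

\subsubsection{The $k$-Eguchi-Hanson metric}

Pedersen's metric \cite{Ped} is (\ref{cal}) with $n=3$ and $\Delta=1-a^4/\rho^4-k\rho^2/6$. We take $k<0$, with $a$ chosen so that the bolt is regular. Again $f$ is increasing, and part 2 holds whenever $\Delta(\rho_0)<4$.

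Some restriction on $\rho_0$ is necessary for part 2. By (\ref{fried}) and (\ref{gauss}), on $\Omega$ we have
\[
A<S(\beta)+f^2\beta'^2=\Delta^{1/3}\left(\frac{4-\Delta}3+\frac{\rho^2\Delta_\rho^2}{36\Delta}\right).
\]
For large $\rho_0$ the bracket is asymptotic to $-2\Delta/9$, so the surface of the body is trapped throughout the contraction.

\subsubsection{$k$-Taub-NUT}

In the normalisation of \cite{MNT}, with $\rho\geq L>0$ and $N=S^3$,
\[
h=\frac{\d\rho^2}{4\Xi}+(\rho^2-L^2)\gamma+4L^2\Xi\,\vartheta^2,\qquad
\Xi=\frac{\rho-L}{\rho+L}\left(1-\frac k{12}(\rho-L)(\rho+3L)\right).
\]
For $k\leq0$ the function $f^3=2L(\rho^2-L^2)\Xi^{1/2}$ is increasing. Also
\[
e^{-6\beta}=\chi-(1-\chi)\frac{kL^2}3,\qquad \chi=\frac{4L^2}{(\rho+L)^2}\in(0,1)\quad\mbox{for }\rho>L.
\]
So part 2 holds for every $\rho_0>L$ when $-12\leq kL^2\leq0$. This includes the Ricci-flat Taub-NUT metric. For fixed $\rho_0$ and $L$, part 3 holds when $kL^2$ is close to $-3$.

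\begin{Rem}\hspace{1cm}
\begin{itemize}
\item The dust does not determine its global exterior, because incoming radiation can be added. The final mass depends on that choice, but the convergence to Schwarzschild does not.
\item The constant in Theorem \ref{relax} comes from a compactness argument and is not estimated in terms of the data.
\item We make no claim about triaxial or non-symmetric perturbations, or about the singularity inside the black hole.
\end{itemize}
\end{Rem}

\end{document}
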